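# Šidák's inequality for Student statistics with arbitrary correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diagonal of a Wishart matrix with $\nu\ge2$ degrees of freedom is positively upper orthant dependent, in every dimension and for every covariance matrix. This is false for $\nu=1$. It follows that Šidák's product inequality holds for arbitrarily correlated two-sided Student statistics with separately estimated variances, for every sample size of at least three. That inequality was asserted in 1967 with an incorrect proof. We also obtain a Studentized Gaussian correlation inequality, and we prove the Mallat–Zeitouni conjecture for complex Gaussian vectors. Following Royen, we work with multivariate gamma distributions, and we use his correlation inequality for the numerators.

## 1. Introduction

### The problem

Take $\nu+1$ independent observations from $N_n(\mu,\Sigma)$. Let $\bar x_i$ and $s_i^2$ be the sample mean and sample variance of coordinate $i$, and put $T_i=\sqrt{\nu+1}\,(\bar x_i-\mu_i)/s_i$. Is it true, for every $\Sigma$ and all $c_i>0$, that

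$$
P(|T_1|\le c_1,\dots,|T_n|\le c_n)\ \ge\ \prod_{i=1}^nP(|T_i|\le c_i)\,? \tag{1}
$$

This is the inequality needed to justify the Šidák correction for ordinary $t$-tests on correlated responses.

### Previous results

Such confidence rectangles go back to Dunn [4]. For known variances, the inequality is the theorem of Šidák [19] and Khatri [10]. Šidák also treated a single variance estimate shared by all coordinates.

Scott [17] asserted (1) in general. His argument used an upper orthant inequality for absolute values of Gaussian variables, which Šidák disproved [20, 21]. Inequality (1) is known in the following cases:

- $n=2$ (Halperin [7]);
- correlations of the form $\rho_{ij}=\lambda_i\lambda_j$ and related structures (Khatri [10], Šidák [20], Jogdeo [8]);
- covariances for which $\Sigma^{-1}$ has nonpositive off-diagonal entries after sign changes of the coordinates (Karlin and Rinott [9]).

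To my knowledge, it has remained open for unrestricted $\Sigma$.

Royen's Gaussian correlation inequality [16] controls the numerators of the $T_i$. For the denominators one needs a lower bound on the probability that all the $s_i$ are *large*, and this event is not convex.

Edelmann, Richards and Royen [5] observed that upper orthant bounds of this kind imply product inequalities for moments. The Gaussian product inequality for moments was recently proved by Ouimet and Greaves [15]. Martínez and Ortega-Moreno [14] gave a version for completely monotone functions, and Wang [22] gave versions for Wishart minors and related subharmonic functions. The indicator functions needed here lie outside these classes.

### New results

Let $R$ be an $n\times n$ correlation matrix, possibly singular. As in [16], let $\Gamma_n(\alpha,R)$ be the distribution with Laplace transform $\det(I+RT)^{-\alpha}$, where $T$ is diagonal and nonnegative. For $\alpha=\nu/2$ it is the law of

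$$
V_i=\tfrac12\sum_{r=1}^{\nu}\big(Y_i^{(r)}\big)^2,\qquad Y^{(1)},\dots,Y^{(\nu)}\ \text{independent } N_n(0,R).
$$

Thus $2V$ is the diagonal of a Wishart matrix.

**Theorem 1 (upper orthants).** *Let $\nu\ge2$ be an integer and let $V\sim\Gamma_n(\nu/2,R)$. For all real $t_1,\dots,t_n$,*

$$
P(V_1>t_1,\dots,V_n>t_n)\ \ge\ \prod_iP(V_i>t_i). \tag{2}
$$

*Equivalently, $E\prod_if_i(V_i)\ge\prod_iEf_i(V_i)$ for all nonnegative nondecreasing functions $f_i$.*

The equivalence follows by writing $f_i=\int_0^\infty\mathbf 1\{f_i>u\}\,du$, since each level set is a half-line and the marginals are continuous.

**Theorem 2 (Studentized correlation inequality).** *Let $X$ be a centered Gaussian vector in $\mathbb R^d$, and let $\|\cdot\|_1,\dots,\|\cdot\|_n$ be arbitrary seminorms on $\mathbb R^d$. Let $S$ be an $n\times n$ Wishart matrix independent of $X$, with an integer number $\nu\ge2$ of degrees of freedom and any scale matrix with positive diagonal. Then*

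$$
P\big(\|X\|_i\le\sqrt{S_{ii}}\ \text{ for all } i\big)\ \ge\ \prod_iP\big(\|X\|_i\le\sqrt{S_{ii}}\big).
$$

*In particular, (1) holds for all $n$, all $\Sigma$ with positive diagonal, and all $\nu\ge2$. It is strict if $\Sigma$ is nonsingular and not diagonal.*

Theorem 2 also covers $F$-statistics and Studentized ranges, one for each response of a multivariate normal linear model with at least two residual degrees of freedom. If $n_0$ of the hypotheses are true, their $p$-values satisfy $P(\min p_i\le u)\le1-(1-u)^{n_0}$. Hence the Šidák and Holm–Šidák procedures control the familywise error rate under arbitrary correlation between the responses.

For shape $\alpha=1$ we prove more. A *complex Gaussian vector* means a complex linear image of a vector with density $\pi^{-n}e^{-|z|^2}$ on $\mathbb C^n$.

**Theorem 3.** *Let $Z$ be a complex Gaussian vector, let $t_i\ge0$, and put $N=\#\{i:|Z_i|^2>t_i\}$. Let $N^*$ be the same count for independent variables with the same marginals. Then*

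$$
E(N-k)_+\ \ge\ E(N^*-k)_+\qquad(k=0,1,2,\dots).
$$

Mallat and Zeitouni [13] conjectured that an eigenbasis of the covariance minimizes the mean square error when a real Gaussian vector is approximated by its $k$ largest coordinates. They proved this for $k=1$. Litvak and Tikhomirov [12] proved it up to a universal constant. Gao, Ji and Liu [6] proved it up to a factor $1+O(k^{-1/2})$ in the retained energy. Over $\mathbb C$ we obtain the exact statement.

**Corollary 4.** *For every complex Gaussian vector in $\mathbb C^n$ and every $k<n$, the expected sum of the $n-k$ smallest squared moduli of the coordinates is minimized, among all orthonormal bases, by an eigenbasis of the covariance.*

**Scope.** Theorems 1 and 2 are both false for $\nu=1$ (Section 5). That counterexample uses different correlation matrices for the numerators and the denominators, so it does not decide (1) for a sample of size two. I leave that case open, as well as the real Mallat–Zeitouni conjecture.

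### Method

Our proof resembles Royen's in containing a shift of shape and an expansion in principal minors. His idea is to regard a Gaussian inequality as a statement about the family $\Gamma_n(\alpha,R)$, to pass from shape $\alpha$ to shape $\alpha+1$, and to use the positivity of the coefficients in

$$
\det(I+RT)=\sum_{J\subseteq\{1,\dots,n\}}\det R_J\prod_{j\in J}t_j,\qquad T=\operatorname{diag}(t_j). \tag{3}
$$

Here $R_J$ is the principal submatrix indexed by $J$, and $\det R_\emptyset=1$.

Royen obtains his shift by differentiating in the correlations. Ours is an induction step by convolution, through the factorization

$$
\det(I+RT)^{-(\alpha+1)}=\det(I+RT)^{-\alpha}\,\det(I+RT)^{-1}.
$$

Section 2 shows that replacing $R$ by $I$ in the last factor can only decrease upper orthant probabilities. This handles all even $\nu$.

For odd $\nu$ the induction would have to start at $\alpha=\frac12$, where (2) is false. However, the shift smooths the indicator functions, and Section 3 proves the smoothed inequality at $\alpha=\frac12$. The proof uses a change of variables whose Jacobian is the polynomial (3).

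## 2. Shape one: proof of Theorem 3

Discard coordinates of variance zero and normalize the others to have variance one. The marginals are continuous, so by approximation we may assume that the covariance is nonsingular. Then $Z_i=\ell_i(\zeta)$, where $\zeta$ has density $\pi^{-n}e^{-|z|^2}$ and $\ell_1,\dots,\ell_n$ are linearly independent linear forms of norm one.

Give $\mathbb C[z_1,\dots,z_n]$ the inner product $E[p(\zeta)\overline{q(\zeta)}]$. It is invariant under unitary changes of variables, and the monomials $z^a/\sqrt{a!}$ are orthonormal.

For $U\subseteq\mathbb N_0^n$, let $W_m(U)$ be the span of the products $\ell_1^{a_1}\cdots\ell_n^{a_n}$ with $a\in U$ and $|a|=m$. These products are linearly independent, so

$$
\dim W_m(U)=\#\{a\in U:|a|=m\}. \tag{4}
$$

In particular, this dimension does not depend on the covariance. Choose an orthonormal basis $\mathcal B_m$ of $W_m(U)$ and set

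$$
b_U(z)=e^{-|z|^2}\sum_{m\ge0}\ \sum_{p\in\mathcal B_m}|p(z)|^2 .
$$

This function does not depend on the chosen bases. It is a partial Bergman density; the localization of such densities is a familiar phenomenon in complex geometry (see, for example, [18]). We need three elementary properties.

**(a)** *If $U\subseteq U'$, then $0\le b_U\le b_{U'}\le1$.*

Indeed, an orthonormal basis of $W_m(U)$ extends to one of $W_m(U')$. For $U=\mathbb N_0^n$, the monomial basis gives $b_U=1$.

**(b)** *Let $\theta>0$, and let $K_1,\dots,K_n$ be independent with $P(K_i=j)=\theta^j(1+\theta)^{-j-1}$ for $j\ge0$. Then $E\,b_U(\sqrt\theta\,\zeta)=P(K\in U)$.*

If $p$ is homogeneous of degree $m$ and has norm one, scaling gives

$$
E\big[e^{-\theta|\zeta|^2}|p(\sqrt\theta\,\zeta)|^2\big]=\theta^m(1+\theta)^{-m-n}.
$$

The right side equals $P(K=a)$ for every $a$ with $|a|=m$. Now sum and use (4).

**(c)** *If $U_i=\{a:a_i\ge m_i\}$, then $b_{U_i}(z)$ is the probability that a Poisson variable of mean $|\ell_i(z)|^2$ is at least $m_i$.*

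The space $W_m(U_i)$ consists of all homogeneous polynomials of degree $m$ that are divisible by $\ell_i^{m_i}$. After a unitary change of variables we have $\ell_i=z_1$, and the monomial basis gives the formula.

Now take $m_i=\lceil\theta t_i\rceil$. Let $U$ be the set of multi-indices that lie in at least $k+1$ of the sets $U_i$. Write $I_i=\mathbf 1\{|Z_i|^2>t_i\}$, and evaluate all the functions $b$ at $\sqrt\theta\,\zeta$. By (a),

$$
b_{U\cap U_i}\le\min(b_U,b_{U_i})\le b_UI_i+|b_{U_i}-I_i| .
$$

Since $0\le b_U\le1$, summing gives

$$
\sum_ib_{U\cap U_i}-k\,b_U\ \le\ (N-k)_++\sum_i|b_{U_i}-I_i| .
$$

Put $N_\theta=\#\{i:K_i\ge m_i\}$. Taking expectations and using (b), we get

$$
E(N_\theta-k)_+\ \le\ E(N-k)_++\sum_iE|b_{U_i}-I_i| .
$$

Let $\theta\to\infty$. We have $P(K_i\ge m_i)=(\theta/(1+\theta))^{m_i}\to e^{-t_i}=P(|Z_i|^2>t_i)$, so $N_\theta$ converges in law to $N^*$. By (c) and Chebyshev's inequality for Poisson variables, $b_{U_i}(\sqrt\theta\,\zeta)\to I_i$ whenever $|Z_i|^2\ne t_i$. Bounded convergence completes the proof. ∎

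If $Y^{(1)},Y^{(2)}$ are independent $N_n(0,R)$ vectors, then $Z=(Y^{(1)}+\mathrm iY^{(2)})/\sqrt2$ is complex Gaussian, and $(|Z_i|^2)_i\sim\Gamma_n(1,R)$. The case $k=n-1$ of Theorem 3 therefore gives

$$
P(V_i>t_i\ \text{ for all } i)\ \ge\ \prod_ie^{-(t_i)_+}\qquad\big(V\sim\Gamma_n(1,R),\ t\in\mathbb R^n\big). \tag{5}
$$

This is Theorem 1 for $\nu=2$. The case $k=n-1$ of Theorem 3 can be viewed as a measure version of Ball's complex plank theorem [2].

## 3. Shape one half

Write $\gamma$ for the standard normal density and $\gamma_R$ for the $N_n(0,R)$ density.

**Proposition 5.** *If $Y\sim N_n(0,R)$ and $s_1,\dots,s_n\ge0$, then*

$$
E\prod_i\min\big(1,e^{(Y_i^2-s_i^2)/2}\big)\ \ge\ \prod_iE\min\big(1,e^{(Y_i^2-s_i^2)/2}\big).
$$

The functions involved are bounded and continuous, so we assume throughout this section that $R$ is nonsingular. Put

$$
r_s(x)=\min\big(1,e^{(s^2-x^2)/2}\big),\qquad \rho_s=\frac{r_s}{\int r_s},\qquad L(x)=\frac{\gamma_R(x)}{\prod_i\gamma(x_i)} .
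$$

Note that $\rho_0=\gamma$. Since $\min(1,e^{(x^2-s^2)/2})\,\gamma(x)=\gamma(s)\,r_s(x)$, Proposition 5 is equivalent to

$$
\int_{\mathbb R^n}L(x)\prod_i\rho_{s_i}(x_i)\,dx\ \ge\ 1. \tag{6}
$$

We first prove (6) for a different family of densities. We then show that each $\rho_s$ is a limit of that family.

### 3.1 A change of variables

Call $\psi$ a *Boole function* (after [3]) if

$$
\psi(x)=\sum_{k=1}^m\frac{a_k}{p_k-x},
$$

where $m\ge0$, the $a_k$ are positive, and the $p_k$ are distinct real numbers.

For a single pole at the origin in each coordinate, the next lemma and the orthogonality argument in its proof are due to Ouimet and Greaves [15]. See [14] for related results on hyperplane arrangements. We need arbitrarily many poles.

**Lemma 6.** *For any Boole functions $\psi_1,\dots,\psi_n$,*

$$
\int L(x)\prod_i\gamma\big(x_i+\psi_i(x_i)\big)\,dx\ \ge\ 1 .
$$

*For $n=1$ equality holds, so $\gamma(x+\psi(x))$ is a probability density.*

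*Proof.* Write $\psi_i(x_i)=\sum_{k=1}^{m_i}a_{ik}/(p_{ik}-x_i)$. Set $\Psi(x)=(\psi_i(x_i))_i$ and $\Phi(x)=x+R\Psi(x)$. The hyperplanes $x_i=p_{ik}$ cut $\mathbb R^n$ into $\prod_i(m_i+1)$ open boxes.

Fix $h\in\mathbb R^n$. On each box, the function

$$
\tfrac12(x-h)^{\mathsf T}R^{-1}(x-h)-\sum_{i,k}a_{ik}\log|x_i-p_{ik}|
$$

is strictly convex and tends to $+\infty$ at the boundary and at infinity. Its gradient is $R^{-1}(\Phi(x)-h)$. Hence $\Phi(x)=h$ has exactly one solution in each box.

Put $u_{ik}(x)=\sqrt{a_{ik}}/(p_{ik}-x_i)$, and let $\Delta(x,y)$ be the diagonal matrix with entries $\sum_ku_{ik}(x)u_{ik}(y)$. Then

$$
\Phi(x)-\Phi(y)=\big(I+R\Delta(x,y)\big)(x-y),\qquad D\Phi(x)=I+R\Delta(x,x).
$$

By (3), $\det D\Phi\ge1$. So $\Phi$ maps each box diffeomorphically onto $\mathbb R^n$. Let $w=1/\det D\Phi$. The first identity also shows that $\det(I+R\Delta(x,y))=0$ for distinct $x,y\in\Phi^{-1}(h)$.

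Define a matrix $M$ whose rows are indexed by $x\in\Phi^{-1}(h)$ and whose columns are indexed by $\kappa\in\prod_i\{0,\dots,m_i\}$:

$$
M_{x,\kappa}=\sqrt{w(x)\det R_J}\ \prod_{i\in J}u_{i\kappa_i}(x),\qquad J=\{i:\kappa_i\ne0\}.
$$

By (3),

$$
(MM^{\mathsf T})_{x,y}=\sqrt{w(x)w(y)}\,\det\big(I+R\Delta(x,y)\big)=\delta_{x,y}.
$$

Since $M$ is square, its columns are also orthonormal. Apply this to the column $\kappa=0$ and to the columns with $|J|=1$. As $\psi_i=\sum_k\sqrt{a_{ik}}\,u_{ik}$, we obtain

$$
\sum_{x\in\Phi^{-1}(h)}w(x)=1,\qquad \sum_{x\in\Phi^{-1}(h)}w(x)\,\psi_i(x_i)\psi_j(x_j)=0\quad(i\ne j). \tag{7}
$$

Let $H(x)=\sum_{i<j}R_{ij}\psi_i(x_i)\psi_j(x_j)$. Expanding the quadratic forms gives

$$
L(x)\prod_i\gamma(x_i+\psi_i(x_i))=\gamma_R(\Phi(x))\,e^{H(x)}.
$$

Change variables on each box, and use $e^H\ge1+H$ together with (7):

$$
\int\gamma_R(\Phi(x))e^{H(x)}dx=\int\gamma_R(h)\sum_{x\in\Phi^{-1}(h)}w(x)e^{H(x)}\,dh\ \ge\ 1 .
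$$

For $n=1$ we have $H=0$, which gives equality. ∎

### 3.2 The Cauchy transform of $\rho_s$

For a finite positive measure $\mu$ on $\mathbb R$, let $G_\mu(z)=\int(z-x)^{-1}\mu(dx)$ on the upper half-plane $\mathbb C^+$. We identify densities with measures. We use two classical facts (see [1, Chapter 3]).

- Suppose $\psi$ is holomorphic on $\mathbb C^+$, $\operatorname{Im}\psi\ge0$, and $|\psi(\mathrm iy)|\le C/y$ for all $y>0$. Then $\psi=-G_\eta$ for a unique positive measure $\eta$ of mass at most $C$. In particular $|\psi(z)|\le C/\operatorname{Im}z$. If also $\psi(-\bar z)=-\overline{\psi(z)}$, then $\eta$ is symmetric.
- If the Cauchy transforms of probability measures converge pointwise to that of a probability measure, then the measures converge weakly.

Boole functions are exactly the functions $-G_\eta$ with $\eta$ finitely supported. For such an $\eta$, put $F(z)=z-G_\eta(z)$. Partial fractions give, for real $h$,

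$$
\frac1{F(z)-h}=\sum_{x:\,F(x)=h}\frac1{F'(x)(z-x)} .
$$

Integrating against $\gamma(h)\,dh$ shows that the density $\rho=\gamma\circ F$ satisfies

$$
G_\rho(z)=G_\gamma\big(z-G_\eta(z)\big)\qquad(z\in\mathbb C^+). \tag{8}
$$

We now show that $\rho_s$ satisfies an identity of the same form. The proof uses a Loewner flow [11] in the half-plane.

**Lemma 7.** *For every $s\ge0$ there is a finite symmetric positive measure $\eta$ such that (8) holds with $\rho=\rho_s$.*

*Proof.* **Step 1: a transport equation.** Let $s>0$ and $m=\int_s^\infty r_s$. Let $\xi$ have density $r_s(x)\mathbf 1\{|x|>s\}/(2m)$, and set

$$
b(z)=E\frac1{z-\xi},\qquad c(z)=\frac1{2s}\int_{-s}^s\frac{du}{z-u}=\frac1s\int_0^s\frac{z}{z^2-u^2}\,du .
$$

Write $G_s=G_{\rho_s}$, so that $G_s=(sc+mb)/(s+m)$. Almost everywhere,

$$
\partial_sr_s=s\,r_s\mathbf 1\{|x|>s\},\qquad \partial_xr_s=-x\,r_s\mathbf 1\{|x|>s\}.
$$

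Differentiation under the integral gives

$$
\partial_sG_s=\frac{sm}{s+m}(b-G_s)=\frac{s^2m}{(s+m)^2}(b-c).
$$

Integration by parts gives

$$
\partial_zG_s=\int\frac{\rho_s'(x)}{z-x}\,dx=\frac m{s+m}(1-zb).
$$

Therefore

$$
\partial_sG_s=v_s\,\partial_zG_s,\qquad v_s=\frac{s^2}{s+m}\cdot\frac{b-c}{1-zb}. \tag{9}
$$

The next step shows in particular that $1-zb$ does not vanish on $\mathbb C^+$.

**Step 2: $\operatorname{Im}v_s\ge0$.** For $0<u<s$, define

$$
A=E\frac{\xi^2-u^2}{\xi^2-z^2},\qquad B=E\frac{\xi^2}{\xi^2-z^2},\qquad C=E\frac1{\xi^2-z^2}.
$$

By the symmetry of $\xi$,

$$
1-zb=B,\qquad b-\frac z{z^2-u^2}=\frac z{u^2-z^2}\,A .
$$

Thus $(b-c)/(1-zb)$ is the average over $u\in(0,s)$ of

$$
g_u(z)=\frac z{u^2-z^2}\cdot\frac AB .
$$

Let $z$ lie in the open first quadrant, and put $\omega=\arg z\in(0,\pi/2)$. As $x$ increases from $0$ to $\infty$, the angle $\varphi(x)=\arg\frac1{x^2-z^2}$ decreases strictly from $\pi-2\omega$ to $0$. Since $|\xi|>u$, both $A$ and $B$ are nonzero and have arguments in $(0,\varphi(u))$.

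We also have $A=B-u^2C$ and $B=1+z^2C$. By the Cauchy–Schwarz inequality,

$$
\operatorname{Im}(A\bar B)=-u^2\operatorname{Im}(C\bar B)=-u^2\operatorname{Im}(z^2)\Big(E|\xi^2-z^2|^{-2}-|C|^2\Big)\le0 .
$$

Hence $\arg A\le\arg B$, and so

$$
0<\omega+\varphi(u)+\arg A-\arg B\le\pi-\omega .
$$

The middle expression is an argument of $g_u(z)$, so $\operatorname{Im}g_u(z)>0$. The second quadrant follows from $g_u(-\bar z)=-\overline{g_u(z)}$.

At $z=\mathrm iy$ we have $0<A\le B$. There $g_u$ is a positive multiple of $\mathrm i$, of modulus at most $1/y$.

The first classical fact above now gives

$$
\operatorname{Im}v_s(z)\ge0,\qquad |v_s(z)|\le\frac s{\operatorname{Im}z}\qquad(z\in\mathbb C^+). \tag{10}
$$

With $v_0=0$, the function $v_s(z)$ is continuous on $[0,\infty)\times\mathbb C^+$ and holomorphic in $z$.

**Step 3: the flow.** Fix $s>0$ and $z\in\mathbb C^+$, and solve

$$
\frac{d}{d\sigma}F_\sigma=v_{s-\sigma}(F_\sigma),\qquad F_0=z,\qquad 0\le\sigma\le s .
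$$

By (10), $\operatorname{Im}F_\sigma$ is nondecreasing and the speed is at most $s/\operatorname{Im}z$. So the solution exists on $[0,s]$, is unique, and depends holomorphically on $z$.

By (9), $G_{s-\sigma}(F_\sigma)$ is constant in $\sigma$. Hence $G_s(z)=G_\gamma(F_s(z))$.

The function $\psi(z)=F_s(z)-z$ satisfies $\operatorname{Im}\psi\ge0$ and $|\psi(z)|\le s^2/\operatorname{Im}z$. By uniqueness it inherits the symmetry $\psi(-\bar z)=-\overline{\psi(z)}$ from $v$. So $\psi=-G_\eta$ with $\eta$ finite, positive and symmetric. For $s=0$, take $\eta=0$. ∎

### 3.3 Approximation

The function $L$ is unbounded, so weak convergence alone will not suffice. We therefore also control moments.

**Lemma 8.** *For each $s\ge0$ there are Boole functions $\psi^{(j)}$ such that the densities $\rho^{(j)}(x)=\gamma(x+\psi^{(j)}(x))$ converge weakly to $\rho_s$ and satisfy*

$$
\int x^{2k}\rho^{(j)}(x)\,dx\le\int x^{2k}\rho_s(x)\,dx\qquad\text{for all } j,k .
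$$

*Proof.* Take $\eta$ from Lemma 7. Let $\eta^{(j)}$ be its image under the rounding map

$$
p\mapsto\operatorname{sgn}(p)\min\big(j,\lfloor j|p|\rfloor/j\big),
$$

and put $\psi^{(j)}=-G_{\eta^{(j)}}$. The measures $\eta^{(j)}$ are symmetric and finitely supported. They converge weakly to $\eta$, and their even moments are at most those of $\eta$. By (8), $G_{\rho^{(j)}}\to G_{\rho_s}$ pointwise, which gives the weak convergence.

For the moment bound, write $\mu_{2k}=\int x^{2k}\,d\mu$ and $\mathcal T_\mu(u)=\int(1+ux^2)^{-1}d\mu$ for $u\ge0$. For $u>0$,

$$
\mathcal T_\mu^{(k)}(u)=(-1)^kk!\int\frac{x^{2k}}{(1+ux^2)^{k+1}}\,d\mu .
$$

By monotone convergence, $\mathcal T_\mu$ is smooth up to $u=0$ if and only if $\mu$ has all moments. In that case its Taylor series at $0$ is $\sum_k\mu_{2k}(-u)^k$.

For symmetric measures, identity (8) at $z=\mathrm i/\sqrt u$ reads

$$
\mathcal T_\rho(u)=D^{-1}\,\mathcal T_\gamma(uD^{-2}),\qquad D=1+u\,\mathcal T_\eta(u). \tag{11}
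$$

Both $\rho_s$ and $\gamma$ have all moments. At $(u,D)=(0,1)$, the derivative of $D^{-1}\mathcal T_\gamma(uD^{-2})$ with respect to $D$ is $-1$. By the implicit function theorem, $D$ is smooth up to $u=0$. So is $\mathcal T_\eta=(D-1)/u$, and therefore $\eta$ has all moments.

Taking Taylor series in (11) and replacing $u$ by $-u$ gives the identity of formal power series

$$
\sum_k\Big(\int x^{2k}\rho\Big)u^k=\sum_k(2k-1)!!\;u^k\Big(1-u\sum_l\eta_{2l}u^l\Big)^{-2k-1}.
$$

It holds for the pair $(\rho_s,\eta)$. It also holds for each pair $(\rho^{(j)},\eta^{(j)})$, because $\rho^{(j)}$ has Gaussian tails. Every coefficient on the right is a polynomial in $\eta_0,\eta_2,\dots$ with nonnegative coefficients. Since $\eta^{(j)}_{2l}\le\eta_{2l}$ for all $l$, the moment bound follows. ∎

*Proof of Proposition 5.* Apply Lemma 8 to each $s_i$, and let $\mu_j=\bigotimes_i\rho_i^{(j)}$. Then $\mu_j$ converges weakly to $\bigotimes_i\rho_{s_i}$. By Lemma 6, $\int L\,d\mu_j\ge1$.

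The eigenvalues of $R$ are at most $n$, so

$$
L(x)\le(\det R)^{-1/2}\exp\big((1-1/n)|x|^2/2\big).
$$

Put $\beta=(1+1/n)(1-1/n)<1$. Summing the moment bounds of Lemma 8 gives

$$
\sup_j\int L^{1+1/n}d\mu_j\le C_R\prod_i\int e^{\beta x^2/2}\rho_{s_i}(x)\,dx<\infty ,
$$

where $C_R$ depends only on $R$. The continuous function $L$ is therefore uniformly integrable under the measures $\mu_j$. Passing to the limit gives (6). ∎

## 4. Proofs of the main results

**Proof of Theorem 1.** Let $2\alpha$ be a positive integer. Take independent vectors $V\sim\Gamma_n(\alpha,R)$ and $V'\sim\Gamma_n(1,R)$, so that $V+V'\sim\Gamma_n(\alpha+1,R)$. We may assume $t_i\ge0$. Condition on $V$ and apply (5):

$$
P(V_i+V_i'>t_i\ \text{ for all } i)\ \ge\ E\prod_ie^{-(t_i-V_i)_+}.
$$

Each $V_i'$ is a standard exponential variable, so $P(V_i+V_i'>t_i)=Ee^{-(t_i-V_i)_+}$. Consequently, (2) holds at shape $\alpha+1$ provided that

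$$
E\prod_ie^{-(t_i-V_i)_+}\ \ge\ \prod_iEe^{-(t_i-V_i)_+} \tag{12}
$$

holds at shape $\alpha$.

At $\alpha=\frac12$, inequality (12) is Proposition 5 with $s_i^2=2t_i$. So (2) holds at shape $\frac32$. It holds at shape $1$ by (5).

The functions $v\mapsto e^{-(t_i-v)_+}$ are nonnegative and nondecreasing. So (2) at shape $\alpha$ implies (12) at shape $\alpha$, and hence (2) at shape $\alpha+1$. Induction covers all shapes $1,\frac32,2,\frac52,\dots$ ∎

**Proof of Theorem 2.** Royen's theorem [16] states that $P(X\in K\cap K')\ge P(X\in K)P(X\in K')$ for every centered Gaussian vector $X$ and all closed convex sets $K,K'$ symmetric about the origin.

Put $f_i(v)=P(\|X\|_i\le\sqrt v)$. Conditioning on $S$ and applying Royen's theorem $n-1$ times gives

$$
P\big(\|X\|_i\le\sqrt{S_{ii}}\ \text{ for all } i\big)\ \ge\ E\prod_if_i(S_{ii}).
$$

The $f_i$ are nonnegative and nondecreasing. Up to positive scale factors in each coordinate, $(S_{ii})_i$ has a law $\Gamma_n(\nu/2,R)$. By Theorem 1, the right side is at least $\prod_iEf_i(S_{ii})$, which is the claimed bound.

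For (1), take $X=\sqrt{\nu+1}\,(\bar x-\mu)$, let $S$ be $\nu$ times the sample covariance matrix, and put $\|x\|_i=\sqrt\nu\,|x_i|/c_i$.

Finally, [16, Theorem 1] gives strict inequality for bounded symmetric rectangles when the covariance is nonsingular and the two blocks of coordinates are correlated. If $\Sigma$ is nonsingular and not diagonal, first split off a coordinate that is correlated with another. The conditional inequality is then strict almost surely, and so (1) is strict. ∎

**Proof of Corollary 4.** For $v\in[0,\infty)^n$, let $e_k(v)$ be the sum of the $n-k$ smallest entries. Then

$$
e_k(v)=\int_0^\infty\big(\#\{i:v_i>t\}-k\big)_+\,dt=\min_{|J|=n-k}\ \sum_{i\in J}v_i .
$$

Let $\mathcal E(d)=E\,e_k(d_1W_1,\dots,d_nW_n)$, where the $W_i$ are independent standard exponential variables.

Let $Z_1,\dots,Z_n$ be the coordinates of the vector in any orthonormal basis, and put $d_i=E|Z_i|^2$. The integral formula and Theorem 3 give

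$$
E\,e_k(|Z_1|^2,\dots,|Z_n|^2)\ge\mathcal E(d).
$$

The remaining step is the majorization argument of [13]. By the second formula for $e_k$, the function $\mathcal E$ is concave and symmetric. By Schur's theorem, $d$ is a convex combination of permutations of the eigenvalue vector $\lambda$. Hence $\mathcal E(d)\ge\mathcal E(\lambda)$, and $\mathcal E(\lambda)$ is the error in an eigenbasis. ∎

## 5. One degree of freedom

The failure of Theorem 1 for $\nu=1$ is due to Šidák [20]. We show that Theorem 2 also fails.

Let $Y\sim N_3(0,R)$ with $R_{ij}=-\frac12$ for $i\ne j$, so that $Y_1+Y_2+Y_3=0$. Let $X\sim N_3(0,I)$ be independent of $Y$. Take $S=YY^{\mathsf T}$ and $\|x\|_i=\varepsilon|x_i|$. The complements of the events in Theorem 2 are $B_i=\{|Y_i|<\varepsilon|X_i|\}$. Each has probability $p=\frac2\pi\arctan\varepsilon$.

Put $Q(x)=P(|X_1|>|x|)$. Then $\int Q=\sqrt{8/\pi}$, and the probability density $q=Q/\int Q$ has variance $\frac23$. Each pair $(Y_i,Y_j)$ has a bounded continuous density whose value at the origin is $1/(\pi\sqrt3)$. By dominated convergence, as $\varepsilon\to0$,

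$$
\varepsilon^{-2}P(B_i\cap B_j)\to\frac8{\sqrt3\,\pi^2},\qquad
\varepsilon^{-2}P(B_1\cap B_2\cap B_3)\to\frac8{\sqrt3\,\pi^2}\sqrt{\frac8\pi}\;(q*q*q)(0).
$$

Polar coordinates give Craig's formula

$$
Q(x)=\frac2\pi\int_0^{\pi/2}e^{-x^2/(2\sin^2\theta)}\,d\theta .
$$

So $q*q*q$ is a mixture of centered normal densities, and its variance is $2$. By Jensen's inequality, $(q*q*q)(0)\ge(4\pi)^{-1/2}$. Inclusion–exclusion now yields

$$
\lim_{\varepsilon\to0}\frac{P(B_1^c\cap B_2^c\cap B_3^c)-(1-p)^3}{\varepsilon^2}\ \le\ \frac1{\pi^2}\left[\frac8{\sqrt3}\Big(3-\frac{\sqrt2}\pi\Big)-12\right]<0,
$$

since the first term in the brackets is less than $11.8$. Thus the hypothesis $\nu\ge2$ in Theorems 1 and 2 cannot be dropped.
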